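\documentclass{article}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ph}{\widehat{P}}
\newcommand{\Sub}{\mathsf{Sub}}
\newcommand{\one}{\mathbf{1}}

\title{Prediction-Centric Learning Beyond Trees:\\ Graphical Models of Bounded Treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time algorithm that learns any discrete graphical model of bounded treewidth well enough to make predictions from a few observed variables. For $p$ variables, treewidth $t$ and alphabet size $q$, it uses $O_{t,q}(k^4\eta^{-2}\log p)$ samples and returns a model of treewidth $t$ whose marginals on all sets of $k$ variables are accurate to within $\eta$ in total variation. The graph is unknown, and nothing is assumed about degrees or potentials. The algorithm tolerates misspecification and adversarial corruption, and the dependence on $p$ and $\eta$ is optimal. Earlier guarantees of this kind concerned tree Ising models with no external field. The learned model contains hidden variables. We show that they cannot be avoided at the same treewidth: without them the problem is NP-hard already for $t=2$. They can, however, be removed by raising the treewidth to $O(tk/\eta)$, which does not depend on $p$.
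\end{abstract}

\section{Introduction}

Graphical models are often fitted to data so that they can later answer small queries: given the values of a few variables, what is the distribution of another one? Bresler and Karzand~\cite{BK} proposed to judge a learned model by this use. For distributions $P,Q$ on $\Sigma^V$, with $|V|=p$ and $|\Sigma|=q$, their \emph{small-set total variation} is
\[
\LL^{(k)}(P,Q)=\max_{A\subseteq V,\ |A|\le k} d_{\mathrm{TV}}(P_A,Q_A).
\]
If it is at most $\eta$, then posteriors given $k-1$ variables have average error at most $2\eta$. Only polynomially many marginals are involved, so about $\log p$ samples suffice to estimate them all. The difficulty is to find, efficiently, a simple model that has these marginals. At this sample size the true graph is in general unidentifiable, and small errors on individual edges can add up along long paths.

For tree Ising models with no external field, Bresler and Karzand showed that the Chow--Liu algorithm succeeds, with a sample size that grows with the largest edge strength. Boix-Adser\`a, Bresler and Koehler~\cite{BBK} removed this dependence and allowed misspecification. Both papers ask about external fields and about graphs with cycles. The second also asks about larger alphabets, and singles out non-tree models as perhaps the most compelling open direction.

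This paper treats all models of bounded treewidth, the standard class in which predictions can be computed exactly and efficiently. Let $\PP_t$ be the set of distributions on $\Sigma^V$ that factorize over the cliques of some graph on $V$ of treewidth at most $t$. The factors are arbitrary nonnegative functions. Thus $\PP_t$ contains all Ising and Potts models on such graphs, with any fields and couplings, as well as models with hard constraints. Let $\PP_t^+$ be the set of marginals on $V$ of models of the same kind that have additional hidden variables. The hidden variables also take values in $\Sigma$ and count toward the treewidth.

\begin{theorem}\label{t:main}
Fix $t\ge1$ and $q\ge2$. There are a constant $C=C(t,q)$ and a deterministic algorithm with the following property. Given $n$ independent samples from any distribution $R$ on $\Sigma^V$, $p\geq 2$, it runs in time polynomial in $p$ and $n$ and returns a model $Q\in\PP_t^+$ with at most $p^2$ nodes. With probability at least $1-\gamma$, for every $P\in\PP_t$ and every $k$,
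\[
\LL^{(k)}(P,Q)\le Ck^2\left(\LL^{(3t+3)}(R,P)+\sqrt{\frac{\log(p/\gamma)}{n}}\right).
\]
In particular, if $R=P\in\PP_t$, then $n\ge C^2k^4\eta^{-2}\log(p/\gamma)$ samples give $\LL^{(k)}(P,Q)\le\eta$.
\end{theorem}

Every estimator needs $\Omega(\eta^{-2}\log p)$ samples, so the dependence on $p$ and $\eta$ is optimal. One output serves for all $k$, and the algorithm need not know the amount of misspecification. The constant $C$ is doubly exponential in $t$, and the exponent of the running time is $O(q^{2t+2})$.

The empirical distribution also has accurate marginals. It is a mixture of $n$ product distributions, however, so its hidden variable needs a number of states that grows with $p$. The point of Theorem~\ref{t:main} is that the treewidth and the alphabet stay exactly those of the target. One would like to avoid hidden variables as well, as is possible for the trees in~\cite{BK,BBK}. This fails as soon as cycles are allowed.

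\begin{theorem}\label{t:hard}
Let $q=64$. Suppose that a randomized algorithm, given samples from an arbitrary $P\in\PP_2$, runs in time polynomial in $p$ and with probability at least $1/2$ returns a model $Q\in\PP_2$ with $\LL^{(4)}(P,Q)<1/8$. Then $\mathsf{NP}=\mathsf{RP}$.
\end{theorem}

So an efficient learner must allow either hidden variables or a larger treewidth. Either concession is enough.

\begin{corollary}\label{c:observed}
Fix $t,q,k$ and $\eta\in(0,1)$. From $O_{t,q}(k^4\eta^{-2}\log(p/\gamma))$ samples of $P\in\PP_t$, one can compute in polynomial time a model $Q$ without hidden variables, of treewidth less than $8(t+1)\lceil 2k/\eta\rceil$, such that $\LL^{(k)}(P,Q)\le\eta$ with probability at least $1-\gamma$.
\end{corollary}

\subsection{Related work}

Besides~\cite{BK,BBK}, prediction-centric learning has been studied for zero-field tree Ising models observed through noise~\cite{NKS}. For zero-field trees, the algorithm of~\cite{BBK} remains preferable to ours: it is much faster and uses no hidden variables. It relies on the fact that correlations multiply along paths and so define a tree metric, which we cannot use here.

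Learning the full joint distribution takes $\Theta(p\log p)$ samples for trees at constant accuracy~\cite{BBK,BGPV,DP}. Latent tree Ising models can be learned in total variation from polynomially many samples~\cite{KDDC}. Structure learning on general graphs is possible with $O(\log p)$ samples when interaction strengths are bounded~\cite{Bresler,KM}. Those results recover edges and parameters, and do not by themselves give accurate long-range marginals.

For bounded treewidth, maximum likelihood estimation is NP-hard~\cite{Srebro}. Narasimhan and Bilmes~\cite{NB} and Chechetka and Guestrin~\cite{CG} learn such models in KL divergence from polynomially many samples. To obtain arbitrarily small error at the same treewidth, they assume a strong connectivity condition. Theorem~\ref{t:hard} shows that some assumption is needed for this, even when the data come from a model in the class. We use the outline of these algorithms, which is dynamic programming over separators and components as in~\cite{ACP}. The idea of finding the components by testing subsets of constant size comes from~\cite{CG}. The new ingredient is a way to fit structure and parameters together so that the error does not grow with $p$.

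Three other ideas have antecedents. Our eviction rule is related to barycentric spanners~\cite{AK} and to streaming coresets of constant size~\cite{Chan}. The contrast between Theorems~\ref{t:main} and~\ref{t:hard} parallels that between hypertree width and query width~\cite{GLS}, and the combinatorial core of Theorem~\ref{t:hard} is a hypergraph support problem in the sense of~\cite{JP}. Corollary~\ref{c:observed} uses the parity embedding familiar from steganography~\cite{AP}.

\subsection{Outline of paper}

Section~\ref{s:prelim} collects background. Section~\ref{s:results} reduces the sampling results to two deterministic statements. Section~\ref{s:alg} gives an example and the algorithm. Section~\ref{s:outline} outlines the proof of the main result, and Section~\ref{s:proof} carries it out. Section~\ref{s:hidden} removes the hidden variables and proves Theorem~\ref{t:hard}. Section~\ref{s:lemmas} proves the two main lemmas.

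\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

Throughout, $D=q^{t+1}$ and $K=3t+3$. The constants $C,C_1,C_2,\dots$ depend only on $t$ and $q$. We write $\|\cdot\|$ for the $\ell_1$ norm, so $\|P-Q\|=2d_{\mathrm{TV}}(P,Q)$. Conditional laws given null events are chosen arbitrarily. In a rooted tree, $\Sub(v)$ consists of $v$ and its descendants.

If $R$ and $R'$ generate a sequence $Z_1,Z_2,\dots,Z_m$ by kernels $M_i$ and $M_i'$, then replacing one kernel at a time gives
\begin{equation}\label{e:hybrid}
\|R-R'\|\le\sum_i\E_R\|M_i(\cdot\mid Z_{<i})-M_i'(\cdot\mid Z_{<i})\|.
\end{equation}

\subsection{Models of bounded treewidth}

A \emph{width-$t$ network} is a rooted tree in which every node $v$ has a set $S_v$ of at most $t$ nodes and a kernel $M_v$ from $\Sigma^{S_v}$ to $\Sigma$. The \emph{bag} of $v$ is $B_v=S_v\cup\{v\}$. We require $S_v=\varnothing$ at the root, and $S_v\subseteq B_u$ when $u$ is the parent of $v$. In particular $S_v$ consists of ancestors of $v$. The law of the network is $\prod_vM_v(x_v\mid x_{S_v})$.

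We use three standard facts~\cite{Lauritzen}. They follow by triangulating the graph and summing out variables from the leaves, and they do not require positivity.
\begin{itemize}
\item[(N1)] $\PP_t$ is the set of laws of width-$t$ networks on $V$. The bags form a tree decomposition, and $S_v$ is the intersection of $B_v$ with its parent bag.
\item[(N2)] Conditioning on the values of any set of variables gives the law of a network with the same tree and the same bags.
\item[(N3)] $X_{\Sub(v)}$ is independent of the remaining variables given $X_{S_v}$, and hence also given the bag of the parent of $v$.
\end{itemize}

\subsection{Approximate conditional independence}

For disjoint sets $A,A',B$, put
\[
\Delta_P(A,A'\mid B)=\|P_{A\cup A'\cup B}-P_{A\cup B}P_{A'|B}\|
=\sum_bP_B(b)\,\|P_{A\cup A'|b}-P_{A|b}\otimes P_{A'|b}\|.
\]
For any two laws $P,R$ on $W=A\cup A'\cup B$,
\begin{equation}\label{e:lip}
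|\Delta_P(A,A'\mid B)-\Delta_R(A,A'\mid B)|\le4\|P-R\|.
\end{equation}
Indeed, $\|R_B(P_{A'|B}-R_{A'|B})\|\le\|R_B-P_B\|+\|P_{A'\cup B}-R_{A'\cup B}\|\le2\|P-R\|$. Hence $P_{A\cup B}P_{A'|B}$ and $R_{A\cup B}R_{A'|B}$ are within $3\|P-R\|$ of each other.

\section{Learning bounded-treewidth models to make predictions}\label{s:results}

\subsection{Main result}

The algorithm sees the data only through \emph{tables}: a rational probability distribution $\Ph_W$ on $\Sigma^W$ for each $W\subseteq V$ with $|W|\le K$. The tables need not be consistent with one another. They are \emph{$\delta$-accurate} for $P$ if $\|\Ph_W-P_W\|\le\delta$ for all such $W$.

\begin{theorem}[Learning from approximate marginals]\label{t:det}
Given tables and a rational $\delta_0\in(0,1]$, a deterministic algorithm using $(pD/\delta_0)^{O(D^2)}$ arithmetic operations, on numbers of polynomial length, returns a width-$t$ network with at most $p^2$ nodes. Its marginal $Q$ on $V$ has the following property. Whenever the tables are $\delta$-accurate for some $P\in\PP_t$, with $\delta\ge\delta_0$,
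\[
\LL^{(k)}(P,Q)\le Ck^2\delta\qquad\text{for all }k.
\]
One can take $C=(2D)^{O(D^2)}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Use the empirical marginals as tables, with $\delta_0=1/n$. There are at most $(p+1)^K2^{q^K}$ events that depend on at most $K$ variables. By Hoeffding's inequality and a union bound, with probability at least $1-\gamma$ the tables are $C'\sqrt{\log(p/\gamma)/n}$-accurate for $R$. Their error for any $P$ is larger by at most $2\LL^{(K)}(R,P)$. Apply Theorem~\ref{t:det}.
\end{proof}

An adversary who changes a fraction $\epsilon$ of the samples moves each table by at most $2\epsilon$, and so adds $O_{t,q}(k^2\epsilon)$ to the loss.

The lower bound is the usual application of Fano's inequality. For $\eta<1/6$ and $j\in V$, let $P^j$ consist of independent bits, all fair except the $j$th, which has mean $1/2+3\eta$. These laws are $3\eta$ apart in $\LL^{(1)}$, and each has KL divergence at most $36\eta^2$ from the uniform law. So for some $j$, any estimator has loss above $\eta$ with probability at least $1-(36n\eta^2+\log2)/\log p$.

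\subsection{Fully observed models}

\begin{proposition}[Removing hidden variables]\label{p:remove}
Let $Q\in\PP_t^+$ be given as a network, let $k\ge1$ and $\eta>0$, and put $m=(t+1)\lceil k/\eta\rceil$. In time $q^{O(m)}$ times a polynomial in the size of the network, one can compute $Q'\in\PP_{8m-1}$ with $\LL^{(k)}(Q,Q')\le\eta$.
\end{proposition}

Corollary~\ref{c:observed} follows by applying Theorem~\ref{t:main} and Proposition~\ref{p:remove}, each with accuracy $\eta/2$.

\section{Illustrative example and algorithm}\label{s:alg}

\subsection{A slowly varying chain}

Let $X_1,\dots,X_p$ be a symmetric $\pm1$ Markov chain that flips with probability $1/p$ at each step, and let $\delta\gg1/p$. Two difficulties are already visible here.

First, $\delta$-accurate tables may report a flip probability of $\delta/2$ for each adjacent pair. A model that matches these pairs gives the endpoints correlation near $0$, while the true value is near $e^{-2}$. So even on the correct graph, the model must be compared with the data at long range. A dynamic program cannot afford to remember every earlier bag for this purpose. Ours remembers only $D$ earlier events, chosen so that checking them controls all the others.

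Second, if $|i-j|\ll\delta p$, then $X_i$ is nearly a copy of $X_j$, and the tables do not reveal on which side of $j$ it lies. Such decisions, made separately for different separators, need not fit into one tree decomposition. We do not force them to fit. Different branches may use the same variable as a separator, and all but one of its occurrences become hidden variables.

\subsection{The algorithm}

The algorithm has a tolerance $\tau>0$, chosen at the end of this section.

\paragraph{Blocks.}
Let $|B|\le t+1$. Call $W\subseteq V\setminus B$, with $2\le|W|\le2t+2$, \emph{tight} if
\[
\Delta_{\Ph_{W\cup B}}(W',W\setminus W'\mid B)>4\tau\qquad\text{for every }\varnothing\ne W'\subsetneq W.
\]
The \emph{blocks of $B$} are the connected components of the hypergraph on $V\setminus B$ whose edges are the tight sets.

\paragraph{Eviction rule.}
Put $\lambda=2D$, and for $1\le i\le D+1$ let
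\[
\omega_i=\lambda^{i^2},\qquad\theta_i=\lambda^{i-i^2}.
\]
We keep a list of entries, oldest first, each with a vector in a common space of dimension at most $D$. When the list reaches $D+1$ entries, with vectors $r_1,\dots,r_{D+1}$, we find $\alpha\ne0$ with $\sum_i\alpha_ir_i=0$. We then delete an entry $j$ that maximizes $|\alpha_j|/\theta_j$. Both choices are made by a fixed deterministic rule.

\paragraph{Tasks.}
Let $1/\rho=\lceil2pD/\tau\rceil$. A \emph{grid vector} has nonnegative coordinates that are multiples of $\rho$ and sum to at most one. The symbol $\lfloor\cdot\rfloor$ applied to a vector rounds its coordinates down to multiples of $\rho$. A \emph{task} $(h,B,F,\mu,\Lambda)$ consists of
\begin{itemize}
\item a depth $h\in\{0,\dots,p\}$, a set $B$ with $|B|\le t+1$, and a block $F$ of $B$;
\item a grid vector $\mu$ on $\Sigma^B$;
\item a list $\Lambda$ of at most $D$ entries $(T,\sigma,r)$, where $|T|\le t+1$, $\sigma\in\Sigma^T$, and $r$ is a grid vector on $\Sigma^B$.
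\end{itemize}
There is also an \emph{initial task}, with $h=0$, $B=\varnothing$, $F=V$, $\mu=1$ and an empty list. Informally, $F$ contains the variables still to be generated and $\mu$ is the law of the current bag. An entry records the joint probability of an earlier event with each value of the current bag.

\paragraph{Moves.}
A \emph{move} chooses $S\subseteq B$ with $|S|\le t$, a label $v\in V\setminus B$, and a kernel $M$ from $\Sigma^S$ to $\Sigma$ whose rows are grid vectors. We do not require $v\in F$. The new bag is $B'=S\cup\{v\}$, and the transition matrix from $\Sigma^B$ to $\Sigma^{B'}$ is
\[
\Gamma(b,b')=\one\{b'_S=b_S\}\,M(b'_v\mid b_S).
\]
The move updates the task in two steps.
\begin{enumerate}
\item Set $\mu'=\lfloor\mu\Gamma\rfloor$, and replace the vector $r$ of every entry by $\lfloor r\Gamma\rfloor$.
\item For each $\sigma\in\Sigma^{B'}$ in a fixed order, append the entry $(B',\sigma,\mu'(\sigma)\one_\sigma)$, where $\one_\sigma$ is a unit vector. Apply the eviction rule whenever the list has $D+1$ entries. Call the final list $\Lambda'$.
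\end{enumerate}
The entries updated in step 1 or appended in step 2 are \emph{active} in the move, whether or not they are then evicted. The \emph{subtasks} are the tasks $(h+1,B',F',\mu',\Lambda')$, where $F'$ ranges over the blocks of $B'$ that meet $F$. The move is \emph{admissible} if every active entry $(T,\sigma,r)$ satisfies
\begin{itemize}
\item[(A1)] $\|r-\Ph_{T\cup B'}(X_T=\sigma,\,X_{B'}=\cdot)\|\le3\tau$;
\item[(A2)] $T$ is disjoint from every block of $B'$ that meets $F$.
\end{itemize}
A task is \emph{solvable} if $h<p$ and it has an admissible move all of whose subtasks are solvable. For $\tau\le4$ there are $(pD/\tau+2)^{O(D^2)}$ tasks and moves. We find the solvable tasks, and a witnessing move for each, in decreasing order of $h$.

\paragraph{Output.}
Suppose the initial task is solvable. We grow a tree in which each node $z$ has a solvable task with set $F_z$, its witnessing move, and a nonempty set $U_z\subseteq F_z$. The root has the initial task and $U=V$. For each subtask of $z$ whose block $F'$ meets $U_z$, we create a child with that subtask and with $U=U_z\cap F'$.

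Write $v_z$ for the label and $B_z$ for the new bag of the move at $z$. The node $z$ carries a variable, drawn from the kernel of its move given the variables that represent $S$ in the parent's bag. This defines a width-$t$ network. Let $Y_z\in\Sigma^{B_z}$ be the values on the bag of $z$. Then $(Y_z)$ is a Markov chain on the tree, with the transition matrices $\Gamma$.

If $v_z\in U_z$, we call $z$ the \emph{home} of $v_z$ and identify its variable with $X_{v_z}$. All other nodes are hidden. Since $U_z$ is disjoint from $S$, the children of $z$ partition $U_z\setminus\{v_z\}$. So every element of $V$ has exactly one home, and $U_z$ is the set of elements whose home lies in $\Sub(z)$. The sets $U_z$ at a given depth are disjoint, so there are at most $p^2$ nodes. We write $Q$ for the law of this network.

Finally, the algorithm tries $\tau=\delta_0,2\delta_0,4\delta_0,\dots$ and uses the first value for which the initial task is solvable.

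\section{Outline of proof}\label{s:outline}

Theorem~\ref{t:det} follows from two propositions. In both, the tables are $\delta$-accurate for some $P\in\PP_t$.

\begin{proposition}[A solution exists]\label{p:complete}
If $\tau\ge\delta$, then the initial task is solvable.
\end{proposition}

\begin{proposition}[Every solution is accurate]\label{p:sound}
If $\tau\le\delta$ and the initial task is solvable, then the output satisfies $\LL^{(k)}(P,Q)\le Ck^2\delta$ for all $k$.
\end{proposition}

Indeed, by Proposition~\ref{p:complete} the search stops at some $\tau\le2\delta$. Proposition~\ref{p:sound} then applies with $2\delta$ in place of $\delta$. All tables are $2$-accurate, so the search always stops by $\tau\le4$.

The proofs rest on two lemmas, proved in Section~\ref{s:lemmas}. The first says that blocks respect every true separation, and that distinct blocks are nearly independent, also for sets larger than those tested.

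\begin{lemma}[Blocks]\label{l:blocks}
Let the tables be $\delta$-accurate for $P\in\PP_t$, let $|B|\le t+1$, and let $F\subseteq V\setminus B$.
\begin{itemize}
\item[(a)] If $\tau\ge\delta$ and $X_F$ is independent of $X_{V\setminus(F\cup B)}$ given $X_B$, then $F$ is a union of blocks of $B$.
\item[(b)] If $\tau\le\delta$ and $F$ is a union of blocks of $B$, then every $A\subseteq V\setminus B$ satisfies
$\Delta_P(A\cap F,A\setminus F\mid B)\le C_1|A|\delta$.
\end{itemize}
\end{lemma}

The second lemma is the reason that errors do not accumulate. An evicted entry is a linear combination of entries that may themselves be evicted later, and each substitution costs an error. The weights in the eviction rule keep the total cost bounded, however many evictions occur.

\begin{lemma}[Eviction]\label{l:evict}
Start with an empty list and perform any finite sequence of the following steps: change the vectors arbitrarily, or append an entry and apply the eviction rule if there are then $D+1$ entries. Let $H$ assign a fixed real number to each entry that ever appears, and let $e\ge0$. Suppose that
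\begin{itemize}
\item[(i)] at each eviction, some linear functional $\varphi$ satisfies $|H(s)-\varphi(r)|\le e$ for each of the $D+1$ entries $s$ and its current vector $r$;
\item[(ii)] $|H(s)|\le e$ for each entry $s$ of the final list.
\end{itemize}
Then $|H(s)|\le2\omega_{D+1}e$ for every entry that ever appears.
\end{lemma}

\paragraph{Sketch of proof of Proposition~\ref{p:complete}}
The true network, with rounded kernels, supplies admissible moves. By Lemma~\ref{l:blocks}(a), each block that has to be generated lies in a single true subtree.

\paragraph{Sketch of proof of Proposition~\ref{p:sound}}
Fix a test function of variables generated far below. For each earlier event, let $H$ be the error that the model makes in the joint expectation of the event and the test function. Conditions (A1) and (A2) make $H$ nearly linear in the stored vectors at every step. Lemma~\ref{l:evict} then bounds the error along a path of any length. A set of $k$ variables spans fewer than $2k$ such paths.

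\section{Proof of main result}\label{s:proof}

We first account for rounding. Consider a chain of at most $p$ moves from the initial task, and let $(Y_z)$ be the Markov chain defined by its matrices $\Gamma$. Suppose that the entry created at step $x$ with value $\sigma$ is active at step $z$, with vector $r$. Then
\begin{equation}\label{e:round}
\|r-\Pr(Y_x=\sigma,\,Y_z=\cdot)\|\le pD\rho\le\tau/2.
\end{equation}
This holds because each rounding costs at most $D\rho$, while neither $\Gamma$ nor the map $\mu\mapsto\mu(\sigma)\one_\sigma$ increases $\ell_1$ distances.

\subsection{A solution exists (proof of Proposition~\ref{p:complete})}

Represent $P$ by a width-$t$ network on $V$. Round each kernel $M_v$ to a kernel $\widetilde M_v$ with grid rows, changing each row by at most $2q\rho\le\tau/p$. For a node $v$, perform the moves $(S_u,u,\widetilde M_u)$ for the proper ancestors $u$ of $v$, in order. Let $h,B,\mu,\Lambda$ be the resulting data, so that $h<p$ is the depth of $v$.

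We claim that the task $(h,B,F,\mu,\Lambda)$ is solvable for every block $F\subseteq\Sub(v)$ of $B$, and for $F=V$ if $v$ is the root. We argue by induction from the leaves, using the move $(S_v,v,\widetilde M_v)$.

By (N3) and Lemma~\ref{l:blocks}(a), the set $\Sub(c)$ is a union of blocks of $B_v$ for each child $c$ of $v$. These sets cover $F\setminus\{v\}$. Hence every block of $B_v$ that meets $F$ lies in some $\Sub(c)$, and its subtask is solvable by induction. The set $T$ of an active entry is the bag of $v$ or of an ancestor of $v$. It is therefore disjoint from each $\Sub(c)$, which gives (A2).

By~\eqref{e:hybrid}, rounding the kernels changes the joint law of $v$ and its ancestors by at most $\tau$. With~\eqref{e:round}, an active vector is within $3\tau/2$ of $P(X_T=\sigma,X_{B_v}=\cdot)$. The table is within $\delta\le\tau$ of this, which gives (A1). \qed

\subsection{Every solution is accurate (proof of Proposition~\ref{p:sound})}

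Here $\tau\le\delta$. Suppose that an entry $(B_x,\sigma,r)$, created at node $x$, is active at node $z$. By (A1) and~\eqref{e:round},
\begin{equation}\label{e:active}
\|r-P(X_{B_x}=\sigma,X_{B_z}=\cdot)\|\le4\delta,\qquad
\|r-Q(Y_x=\sigma,Y_z=\cdot)\|\le\delta.
\end{equation}
Taking $x=z$ and summing over $\sigma$ gives
\begin{equation}\label{e:bag}
\|P_{B_z}-Q(Y_z=\cdot)\|\le5D\delta.
\end{equation}

\begin{lemma}[End-to-end error on a path]\label{l:path}
Let $x$ be a node of the output, $y\in\Sub(x)$ and $\varnothing\ne A\subseteq U_y$. Let $J$ be the law of $(Y_x,Z)$, where $(Y_x,Y_y)$ is drawn from $Q$ and then $Z$ is drawn from $P(X_A=\cdot\mid X_{B_y}=Y_y)$. Then $J$ is within $C_2|A|\delta$, in $\ell_1$, of the law of $(X_{B_x},X_A)$ under $P$.
\end{lemma}

\begin{proof}
Fix $f:\Sigma^A\to[-1,1]$. For $z$ on the path from the root to $y$, define two vectors in $[-1,1]^{\Sigma^{B_z}}$ by
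\[
f_z=\E_P[f(X_A)\mid X_{B_z}=\cdot],\qquad g_z=\E_Q[f_y(Y_y)\mid Y_z=\cdot].
\]
Here $g_z$ is computed from the transition matrices, so $g_y=f_y$. For the entry $s$ created with value $\sigma$ at a node $u$ of this path, put
\[
H(s)=\E_P\big[\one\{X_{B_u}=\sigma\}f(X_A)\big]-\E_Q\big[\one\{Y_u=\sigma\}f_y(Y_y)\big].
\]

Suppose $s$ is active at $z$, with vector $r$. Let $F$ be the union of the blocks of $B_z$ that meet $F_z$. Since $A\subseteq U_y\subseteq U_z\subseteq F_z$, we have $A\setminus B_z\subseteq F$. By (A2), $B_u\cap F=\varnothing$. Lemma~\ref{l:blocks}(b) therefore gives
\[
\Delta_P(A\setminus B_z,\,B_u\setminus B_z\mid B_z)\le C_1(|A|+t+1)\delta.
\]
Up to this error, the first term of $H(s)$ equals $\langle P(X_{B_u}=\sigma,X_{B_z}=\cdot),f_z\rangle$. By the Markov property of $Q$, the second term equals $\langle Q(Y_u=\sigma,Y_z=\cdot),g_z\rangle$ exactly. Using~\eqref{e:active},
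\[
|H(s)-\langle r,f_z-g_z\rangle|\le e,\qquad\text{where }e=C_1(|A|+t+1)\delta+5\delta.
\]

Apply Lemma~\ref{l:evict} to the list along the path. The last display gives hypothesis (i). At $z=y$ it also gives hypothesis (ii), because $f_y=g_y$. Hence $|H(s)|\le2\omega_{D+1}e$ for every entry created at $x$. This holds for every $f$. Choosing the worst $f$ for each $\sigma\in\Sigma^{B_x}$ and summing bounds the $\ell_1$ distance by $2D\omega_{D+1}e$.
\end{proof}

Now fix $k$. For a node $x$ and a nonempty $A\subseteq U_x$ with $|A|\le k$, let $\mathsf{err}(x,A)$ be the $\ell_1$ distance between the law of $(X_{B_x},X_A)$ under $P$ and the law of $(Y_x,X_A)$ under $Q$.

Let $y$ be the lowest common ancestor of the homes of the elements of $A$. Let $A_1,\dots,A_j$ be the nonempty intersections of $A$ with the sets $U$ of the children of $y$. They partition $A\setminus\{v_y\}$, and they lie in distinct blocks of $B_y$. For $b\in\Sigma^{B_y}$, write $P_{A|b}$ and $Q_{A|b}$ for the laws of $X_A$ given $X_{B_y}=b$ and given $Y_y=b$, respectively.

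Under $Q$, the variables $Y_x$ and $X_A$ are independent given $Y_y$. So Lemma~\ref{l:path} and~\eqref{e:bag} give
\begin{align*}
\mathsf{err}(x,A)&\le C_2k\delta+\sum_bQ(Y_y=b)\,\|P_{A|b}-Q_{A|b}\|\\
&\le C_2k\delta+10D\delta+\sum_bP_{B_y}(b)\,\|P_{A|b}-Q_{A|b}\|.
\end{align*}
If $v_y\in A$, this coordinate equals $b_{v_y}$ under both laws and can be ignored. On the other coordinates, $Q_{A|b}=\bigotimes_iQ_{A_i|b}$. Applying Lemma~\ref{l:blocks}(b) once for each $A_i$ shows that $P_{A|b}$ is within $jC_1k\delta$ of $\bigotimes_iP_{A_i|b}$, on average over $b$. By~\eqref{e:bag} again,
\[
\sum_bP_{B_y}(b)\,\|P_{A_i|b}-Q_{A_i|b}\|\le\mathsf{err}(y,A_i)+5D\delta.
\]
Combining these bounds,
\[
\mathsf{err}(x,A)\le(j+1)C_3k\delta+\sum_{i=1}^j\mathsf{err}(y,A_i).
\]

Unroll this recurrence, starting with $x$ the root. The nodes $y$ that occur are distinct, and each is a home or a lowest common ancestor of two homes. There are at most $2k-1$ of them, so the factors $j+1$ sum to at most $4k$. Thus $\|P_A-Q_A\|\le4C_3k^2\delta$. Since $\omega_{D+1}=(2D)^{(D+1)^2}$ and $C_1=O(t)$, the constant has the stated size. \qed

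\section{The role of hidden variables}\label{s:hidden}

\subsection{Removing hidden variables (proof of Proposition~\ref{p:remove})}

We keep only a sparse set of hidden states, and store each of them as a checksum of nearby observed variables.

View $Q$ as a Markov chain on a tree, whose states $Y_z$ are the bag values, padded to lie in $\Sigma^{t+1}$. Attach each $X_v$, $v\in V$, as a new leaf below its own node, and delete subtrees that contain no such leaf. By duplicating states, arrange that every node has at most two children. Add a new root with a constant state and one child.

\paragraph{Groups.}
We mark internal nodes from the bottom up. A leaf below $z$ is \emph{free at $z$} if no marked node lies strictly between it and $z$. Mark $z$ if at least $2m$ leaves are free at $z$, or if $z$ has two children whose subtrees both contain marked nodes, or if $z$ is the root.

An unmarked node has fewer than $2m$ free leaves, and at most one topmost marked node below it. So the marked nodes form a tree $\mathcal M$ with at most two children per node. The sets $G_z$ of leaves free at $z$, for $z\in\mathcal M$, partition $V$ and satisfy $|G_z|<4m$. A non-root node with fewer than two children in $\mathcal M$ has $|G_z|\ge2m$. Summing out the unmarked internal nodes writes the joint law as
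\[
\prod_{z\in\mathcal M}Q(x_{G_z},y_{\mathrm{ch}(z)}\mid y_z),
\]
where $\mathrm{ch}(z)$ is the set of children of $z$ in $\mathcal M$.

\paragraph{Checksums.}
We give each non-root $z\in\mathcal M$ a set $E_z$ of $m$ observed variables. If $z$ has fewer than two children, take $E_z\subseteq G_z$. Otherwise, follow the path that goes to the second child of $z$ and then always to the first or only child, ending at a leaf $\ell(z)$ of $\mathcal M$. Take $E_z\subseteq G_{\ell(z)}\setminus E_{\ell(z)}$. With their starting points removed, these paths are pairwise disjoint. Hence so are the sets $E_z$.

Identify $\Sigma$ with $\mathbb Z_q$, and split each $E_z$ into $t+1$ strips of $\lceil k/\eta\rceil$ variables. Draw $(Y,X)$ from $Q$. Independently in each strip, pick a uniformly random variable and overwrite it, so that the $i$th strip of $E_z$ sums to the $i$th coordinate of $Y_z$. Let $X'$ be the result and $Q'$ its law. Each variable changes with probability at most $\eta/k$, so $\LL^{(k)}(Q,Q')\le\eta$.

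\paragraph{Treewidth.}
The joint law of $(Y_z)_{z\in\mathcal M}$ and $X'$ has one factor for each $z\in\mathcal M$. That factor involves $x'_{G_z}$, $y_z$ and $y_{\mathrm{ch}(z)}$, and also $y_{z'}$ if $z=\ell(z')$. Every non-root state $Y_z$ equals the vector of strip sums of $X'_{E_z}$. Substituting these sums for the states gives a factorization of $Q'$ itself.

Let the bag of $z$ consist of $G_z$, $E_z$, the sets $E_c$ for $c\in\mathrm{ch}(z)$, and $E_{z'}$ if $z$ lies on the path leaving $z'$. It contains all variables in the factor of $z$, and it has fewer than $8m$ elements. A variable in $E_z$ occurs exactly in the bags of $z$, of its parent, and of the path leaving $z$ if there is one. Every other variable occurs in one bag. So the bags form a tree decomposition. The factors can be tabulated by message passing in the stated time. \qed

\subsection{Hardness without hidden variables (proof of Theorem~\ref{t:hard})}

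We reduce from \textsc{3-Partition}, which is NP-complete with unary input~\cite{GJ}. An instance consists of integers $a_1,\dots,a_{3m}\in(b/4,b/2)$ with sum $mb$. The question is whether they can be split into $m$ groups, each of sum $b$.

\paragraph{Construction.}
Let $N=5(mb+m+1)$. Divide the positions $1,\dots,N$ into $m+1$ \emph{walls} of length $5$, alternating with $m$ \emph{slots} of length $5b$. The variables are a \emph{spine} $u_0,\dots,u_N$ and $N$ \emph{hubs}, each hub having a type in $\mathbb Z_5$. For each wall position $i$ there is a hub $w_i$ of type $i\bmod5$. For each item $a_j$ there is a \emph{chain} of $5a_j$ hubs, of types $1,2,\dots,5a_j$ modulo $5$.

Take independent uniform bits of two kinds, and let the value of each variable be the list of bits that it \emph{carries}, padded with zeros.
\begin{itemize}
\item There are five \emph{colors}, indexed by $\mathbb Z_5$. The variable $u_i$ carries colors $i$ and $i+1$. A hub of type $c$ carries every color except $c$.
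\item Each \emph{link} is a bit carried by exactly two variables. We link consecutive spine variables, consecutive hubs of a chain, and each $w_i$ to both $u_{i-1}$ and $u_i$.
\end{itemize}
No variable carries more than six bits, so $q=64$ suffices. Let $P$ be the resulting law. It can be sampled without solving the instance.

\paragraph{A partition gives $P\in\PP_2$.}
Put $w_i$ at position $i$, and fill the slots with the chains according to the partition. The hub $h_i$ at position $i$ then has type $i$. In the sequence $u_0,h_1,u_1,\dots,h_N,u_N$, join variables at distance at most two. This graph has treewidth two and contains every link as an edge. Any two consecutive terms together carry all five colors, so the carriers of each color induce a connected subgraph. Thus agreement among the copies of every bit can be imposed along edges, and $P$ factorizes over the graph.

\paragraph{An accurate model gives a partition.}
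Consider a tree decomposition with bags of size at most three, in which adjacent bags meet in a \emph{separator} of size at most two. Call it \emph{valid} if the following holds for every tree edge: each bit carried on both sides of the edge is carried by a member of its separator. Validity can be checked in polynomial time.

The decomposition of a width-two network $Q$ on $V$ with $\LL^{(4)}(P,Q)<1/8$ is valid. Otherwise, two variables $v,v'$ on opposite sides of a separator $S$ share a bit that $S$ does not carry. Then $\Delta_Q(v,v'\mid S)=0$ and $\Delta_P(v,v'\mid S)\ge1$, contradicting~\eqref{e:lip}.

We show that a valid decomposition yields a partition. By validity, linked variables share a bag. Let $B^0,\dots,B^r$ be a path of bags from one containing $S^0=\{u_0,w_1\}$ to one containing $S^{r+1}=\{u_N,w_N\}$. Let $S^j=B^{j-1}\cap B^j$ for $1\le j\le r$. Both end sets carry all five colors, so every $S^j$ does. Every $S^j$ also meets the spine, which is a linked path from one end to the other. Two spine variables carry at most four colors. Hence $S^j$ consists of one spine variable and one hub.

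The index of the spine variable in $S^j$ is nondecreasing in $j$. Indeed, if $u_i\in S^j$ and a later separator contained $u_{i'}$ with $i'<i$, then the linked path $u_0,\dots,u_{i'}$ would cross $S^j$ without meeting it.

Suppose the index rises from $i$ in $S^j$ to $i'$ in $S^{j+1}$. Both sets lie in $B^j$, so they have the same hub $h$, and $B^j=\{u_i,u_{i'},h\}$. The color missing from $h$ is carried by both $u_i$ and $u_{i'}$. So either $i'=i+1$ or $i'\ge i+4$. In the second case, the linked variables $u_{i+1},\dots,u_{i'-1}$ avoid $B^j$, so they all lie beyond a single edge at $B^j$. The separator of that edge must be $\{u_i,u_{i'}\}$, which carries at most three colors. But these variables carry at least four colors, all of them also carried in $B^j$. This contradicts validity.

Therefore the path contains, in order, bags $\{u_{i-1},u_i,h_i\}$ for $i=1,\dots,N$, where $h_i$ is a hub of type $i$. For $i<l<i'$, the $i$th and $i'$th of these bags are separated by $\{u_{l-1},h_l\}$. This has three consequences.
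\begin{itemize}
\item The $h_i$ are distinct. If $h_i=h_{i'}$ with $i<i'$, then $i'\ge i+5$, and taking $l=i+1$ forces $h_i=h_{i+1}$, whose type is different. So each of the $N$ hubs has exactly one position.
\item Linked hubs have consecutive positions. Otherwise a separator between them carries their link without containing either one.
\item Each $w_i$ has position $i$. Otherwise its position differs from $i$ by at least five, and $l=i+2$ or $l=i-2$ gives a separator that cuts its link to $u_i$.
\end{itemize}
So each chain occupies an interval within one slot, and the chains fill the slots exactly. This is the required partition.

Finally, run the assumed learner on samples from $P$, cutting it off at its time bound. Convert its output to a width-two network, and accept if the decomposition is valid. A yes-instance is accepted with probability at least $1/2$, and a no-instance is never accepted. \qed

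\section{Proofs of the block and eviction lemmas}\label{s:lemmas}

\begin{proof}[Proof of Lemma~\ref{l:blocks}]
(a) Suppose that a set $W\subseteq V\setminus B$ of size at most $2t+2$ meets both $F$ and its complement. Then $\Delta_P(W\cap F,W\setminus F\mid B)=0$. By~\eqref{e:lip}, the value computed from the table is at most $4\delta\le4\tau$. So $W$ is not tight.

(b) We first treat a set $W\subseteq V\setminus B$ with $|W|\le2t+2$. If $W$ is neither tight nor a singleton, it splits into two parts with $\Delta_P\le4\tau+4\delta\le8\delta$. Continue splitting until all parts are tight or singletons, which takes at most $2t+1$ splits. Then $P_{W\cup B}$ is within $8(2t+1)\delta$ of a law under which the parts are independent given $X_B$. Each part lies in one block, hence inside or outside $F$. By~\eqref{e:lip},
\begin{equation}\label{e:small}
\Delta_P(W\cap F,W\setminus F\mid B)\le e_0,\qquad\text{where }e_0=32(2t+1)\delta.
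\end{equation}

For general $A$, represent $P$ by a width-$t$ network. Let $I$ be the closure of $A$ under lowest common ancestors in its tree, so $|I|\le2|A|$. Order $I$ with ancestors first. For $u\in I$, let $\pi(u)$ be its nearest proper ancestor in $I$. For the top node, interpret $B_{\pi(u)}$ as the empty set.

Fix $b$ with $P_B(b)>0$, and put $R=P(\cdot\mid X_B=b)$ and $Z_u=X_{B_u\setminus B}$. Under $R$, the tuple $Z_u$ is independent of the earlier tuples given $Z_{\pi(u)}$. To see this, let $c$ be the child of $\pi(u)$ with $u\in\Sub(c)$. As $I$ is closed under lowest common ancestors, no earlier element of $I$ lies in $\Sub(c)$, so the earlier bags avoid $\Sub(c)$. Also $B_u\subseteq\Sub(c)\cup B_{\pi(u)}$. The claim now follows from (N2) and (N3).

Split $Z_u$ into its coordinates $Z_u'$ inside $F$ and $Z_u''$ outside $F$. Let $R^*$ generate the tuples by the kernels
\[
R(Z_u'\mid Z_{\pi(u)}')\,R(Z_u''\mid Z_{\pi(u)}'').
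\]
Under $R^*$, the families $(Z_u')_{u\in I}$ and $(Z_u'')_{u\in I}$ are independent. Put $W_u=(B_u\cup B_{\pi(u)})\setminus B$ and $d_u(b)=\|R_{W_u}-R_{W_u\cap F}\otimes R_{W_u\setminus F}\|$. When~\eqref{e:hybrid} is applied to $R$ and $R^*$, the term for $u$ is at most
\[
\big\|R(Z_{\pi(u)},Z_u)-R(Z'_{\pi(u)},Z'_u)\otimes R(Z''_{\pi(u)},Z''_u)\big\|
+\big\|R(Z'_{\pi(u)})\otimes R(Z''_{\pi(u)})-R(Z_{\pi(u)})\big\|\le2d_u(b).
\]
Since $|W_u|\le2t+2$, the average of $d_u(b)$ over $b$ is at most $e_0$ by~\eqref{e:small}.

Each $X_v$ with $v\in A$ is a coordinate of $Z_v$. Hence $P_{A\cup B}$ is within $4|A|e_0$ of a law under which $X_{A\cap F}$ and $X_{A\setminus F}$ are independent given $X_B$. A final application of~\eqref{e:lip} gives the bound $16|A|e_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:evict}]
We prove, by induction backward in time, that an entry in position $i$ satisfies $|H|\le2\omega_ie$. This holds for the final list by (ii). Changing vectors or appending an entry does not alter existing positions, so only evictions need attention.

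Consider the eviction of entry $j$ from the list $s_1,\dots,s_{D+1}$. For $i\ne j$, the new position of $s_i$ is $i'=i$ if $i<j$, and $i'=i-1$ if $i>j$. By induction, $|H(s_i)|\le2\omega_{i'}e\le2\omega_ie$. It remains to bound $H(s_j)$.

The choice of $j$ ensures that $\alpha_j\ne0$ and $|\alpha_i/\alpha_j|\le\theta_i/\theta_j$. Moreover,
\[
\theta_i\omega_{i'}=\lambda^i\quad(i<j),\qquad\theta_i\omega_{i'}=\lambda^{1-i}\quad(i>j).
\]
Both values are at most $\lambda^{j-1}=\theta_j\omega_j/\lambda$. Summing over the $D$ indices $i\ne j$,
\[
\sum_{i\ne j}\Big|\frac{\alpha_i}{\alpha_j}\Big|\,\omega_{i'}\le\frac{D\omega_j}{\lambda}=\frac{\omega_j}{2}.
\]
Since $r_j=-\sum_{i\ne j}(\alpha_i/\alpha_j)r_i$, hypothesis (i) gives
\[
|H(s_j)|\le e+\sum_{i\ne j}\Big|\frac{\alpha_i}{\alpha_j}\Big|\big(|H(s_i)|+e\big)
\le e+3e\cdot\frac{\omega_j}{2}\le2\omega_je,
\]
where the last step uses $\omega_j\ge2$.
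\end{proof}

\section*{Discussion}

For prediction from a few variables, models of bounded treewidth can be learned efficiently at the same rate in $p$ and $\eta$ as zero-field trees. The one qualitative change is that the learner needs hidden variables or extra width.

Several questions remain. We do not know whether the treewidth in Corollary~\ref{c:observed} can be made independent of $\eta$, or whether Theorem~\ref{t:hard} holds for binary variables. We do not expect the factor $k^4$, or the doubly exponential dependence on $t$, to be tight. Finally, our blocks are defined by conditioning on observed separators, so the proof does not cover targets that themselves have hidden variables.

\end{document}
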